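\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ove}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The moduli space of stable curves and K-stability]{The Moduli Space of Stable Curves and K-stability: the Deligne--Mumford Compactification is a K-moduli Space}
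\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth curve $C$ of genus $g\geq 2$ determines a K-polystable Fano variety $Y_C$, a finite quotient of the moduli space of rank two bundles on a characteristic cover of $C$. In this article, we find all K-polystable limits of these varieties and show that their deformations are unobstructed. We deduce that $\ove{M}_g$, and more generally $\ove{M}_{g,n}$, is isomorphic as a scheme to a connected component of a K-moduli space of Fano varieties. Thus in every genus the Hassett--Keel program begins with a K-moduli space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A smooth curve $D$ of genus $\gamma\geq 3$ determines, and is determined by, the Fano manifold $N_D$ of stable rank two bundles with a fixed determinant of odd degree. The deformations of $N_D$ are those of $D$ (ref.\ \cite{NR75a}), and Cheltsov and Ross \cite{CR26} have proved that $N_D$ is always K-stable, extending a result of Keller for general $D$. Hence K-moduli theory produces compactifications of moduli spaces of curves, and one wants to compare them with the Deligne--Mumford compactification and its birational models.

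In genus three, four and six, models in the Hassett--Keel program have been described using K-moduli of surface pairs (ref.\ \cite{ADL19,ADLW25,Zha22,Zha23}). These results depend on a del Pezzo surface containing the general curve, which is not available in large genus. We use bundles instead. The main task is then to control the K-stability of the degenerations of $N_D$, for every curve in a boundary stratum and not only for a general one.

We call a singular stable curve \emph{thick} if it has no separating node and all its irreducible components are smooth of genus at least $5$. To a thick curve $D$ we attach a Fano variety $X_D$ with a torus action, by gluing moduli spaces of parabolic bundles on the components. This construction goes back to Hurtubise--Jeffrey \cite{HJ00} and Manon \cite{Man18}. The technical core of the paper is the following.

\begin{theorem}\textup{(Theorems \ref{polystable} and \ref{unobstructed})}
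Let $D$ be a thick curve of genus $\gamma$ with $\delta$ nodes. Then $X_D$ is the K-polystable limit of $N_{D_t}$ for every smoothing $D_t$ of $D$. The deformation space of $X_D$ is smooth of dimension $3\gamma-3+\delta$.
\end{theorem}

Recall that the Hassett--Keel program studies the log canonical models $\ove{M}_g(\alpha)$, and that it begins with $\ove{M}_g(\alpha)=\ove{M}_g$ for $9/11<\alpha\leq 1$ (ref.\ \cite{HH09}). Every singular stable curve becomes thick on a suitable characteristic cover. If $D\to C$ is this cover, with Galois group $H$, then an extension $\wh{H}$ of $H$ by $\Pic^0(D)[2]$ acts on $N_D$, and we set $Y_C=N_D/\wh{H}$. The same construction applies to pointed curves. Our main result is the following.

\begin{theorem}\label{intro-main}\textup{(Theorem \ref{main})}
Let $2g-2+n>0$. The assignment $C\mapsto Y_C$ extends to an isomorphism of schemes from $\ove{M}_{g,n}$ onto a connected component of the K-moduli space of $\mb{Q}$-Fano varieties. The K-moduli stack is smooth over this component. In particular, for every $g\geq 2$ and $9/11<\alpha\leq 1$, the model $\ove{M}_g(\alpha)$ is such a component.
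\end{theorem}

The statement involves no boundary divisor and no normalization. It also says that $\ove{M}_{g,n}$ is the whole component: every K-polystable Fano variety connected to $Y_C$ through K-semistable families comes from a unique stable curve. We do not obtain the models with $\alpha\leq 9/11$; see Remark \ref{limits}.

Sections 3.1 and 3.2 adapt the method of \cite{CR26} to parabolic bundles with arbitrary weights. The ideas of finding a Prym variety in a destabilizing center, of differentiating sections in its normal directions, and of bounding the result with bisecant Hecke curves are theirs. Here we obtain the differential operators from Serre vanishing on the moduli space of Higgs bundles, and we must work with two Prym varieties at once. The passage to arbitrary valuations and to products follows arguments of Zhuang \cite{Zhu20,Zhu21}.

\section{Preliminaries}

We work over $\mb{C}$. In this section, we recall the results on K-stability and on parabolic bundles that we need, and construct the varieties $X_D$.

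\subsection{K-stability and K-moduli}

All valuations are divisorial or trivial; this class is closed under restriction to subfields. Let $L$ be a big line bundle on a smooth projective variety $M$. An \emph{$r$-basis type divisor} of $L$ is $\frac{1}{rh^0(rL)}\sum \operatorname{div}(s_i)$, where $(s_i)$ is a basis of $H^0(M,rL)$. The largest value $S_r(L;w)$ of a valuation $w$ on such divisors is attained by every basis compatible with the filtration defined by $w$. Any two filtrations of a vector space admit a common compatible basis. The limit $S(L;w)=\lim S_r(L;w)$ is homogeneous and continuous on the big cone (ref.\ \cite{BJ20}). We write $A_M(w)$ for the log discrepancy, and $\beta_X(v)=A_X(v)-S(-K_X;v)$ on a $\mb{Q}$-Fano variety $X$. The Futaki invariant of a special test configuration is a positive multiple of $\beta_X(v)$, where $v$ is the associated valuation.

\begin{theorem}\label{Kfacts}
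Let $X$ be a $\mb{Q}$-Fano variety.
\begin{enumerate}
\item[(i)] \textup{(ref.\ \cite{Zhu21}, \cite[Theorem 2.7]{ADL23})} Suppose that a reductive group acts on $X$, and that every equivariant special test configuration has non-negative Futaki invariant, which vanishes only for products. Then $X$ is K-polystable.
\item[(ii)] \textup{(ref.\ \cite{BX19})} If $X$ is K-polystable and $v$ is divisorial with $\beta_X(v)=0$, then $v$ induces a special test configuration with central fiber isomorphic to $X$.
\item[(iii)] \textup{(ref.\ \cite{LZ22})} If $X\to Y$ is a finite Galois cover, \'etale in codimension one, then $X$ is K-polystable if and only if $Y$ is.
\item[(iv)] \textup{(ref.\ \cite{LXZ22,Xu25,AHR20})} K-semistability is open in $\mb{Q}$-Gorenstein families. The K-semistable $\mb{Q}$-Fano varieties of given dimension and volume form an Artin stack of finite type. It has a projective good moduli space, whose points are the K-polystable varieties. Near such a point $[X]$, the stack is, \'etale locally on the good moduli space, of the form $[\Spec \mathsf{A}/\Aut(X)]$, with $\Aut(X)$ reductive.
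\end{enumerate}
\end{theorem}

\subsection{Geometry of moduli of parabolic bundles}\label{parabolic}

Let $D$ be a smooth curve of genus $\gamma\geq 5$, let $N=N_D$, and let $\mc{E}$ be a Poincar\'e bundle on $N\times D$.

\begin{theorem}\label{Nfacts}
\textup{(i) (ref.\ \cite{NR75a})} We have $H^0(N,T_N)=H^0(N,\ad\mc{E}_x)=0$. The Kodaira--Spencer maps $H^1(D,T_D)\to H^1(N,T_N)$ and $T_xD\to H^1(N,\ad \mc{E}_x)$ are isomorphisms.

\textup{(ii) (ref.\ \cite{KP95})} Every isomorphism $N_D\simeq N_{D'}$ is given by an isomorphism of curves and tensoring by a line bundle.

\textup{(iii) (ref.\ \cite[Theorem 1.1]{CR26})} The Fano manifold $N$ is K-stable.
\end{theorem}

Fix distinct points $x_1,\dots,x_m\in D$, with $m\geq 1$, and a line bundle $\xi$. A quasi-parabolic bundle is a rank two bundle $E$ of determinant $\xi$ with lines $\ell_j\subset E_{x_j}$. For $I\subseteq\{1,\dots,m\}$, the elementary transformation along the $\ell_j$, $j\in I$, is a quasi-parabolic bundle $E^I$ of determinant $\xi(-\sum_{j\in I}x_j)$. The map $E\mapsto E^I$ is an isomorphism of moduli stacks. Let $M^I$ be the moduli space of those $E$ for which the vector bundle $E^I$ is stable, and let $M^{\circ}=\bigcap_I M^I$. Choose $I$ with $\deg E^I$ odd and put
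$$M:=M^I\simeq\mb{P}(\mc{E}_{x_1})\times_N\cdots\times_N\mb{P}(\mc{E}_{x_m}).$$
Non-stable bundles have codimension at least $\gamma-1$ in their moduli stack, so the complement of $M^\circ$ in each $M^I$ has codimension at least $4$. By Theorem \ref{Nfacts}(i),
\begin{equation}\label{TM}
H^0(M,T_M)=0,\qquad h^1(M,T_M)\leq 3\gamma-3+m.
\end{equation}

We use the following standard facts (ref.\ \cite{MS80,Pau96,LS97,MY20}). A line bundle on $M$ is determined by a vector $(k,\lambda_1,\dots,\lambda_m)$. Its \emph{level} $k$ is its degree on a Hecke curve at an unmarked point, and $\lambda_j$ is its degree on the curve obtained by varying $\ell_j$. We have $-K_M=(4,2,\dots,2)$.

Passing to $E^I$ replaces $\lambda_j$ by $k-\lambda_j$ for $j\in I$. If $|I|$ is even, we can tensor by a line bundle to restore the determinant, so this substitution preserves $h^0$. Effective classes satisfy $0\leq\lambda_j\leq k$.

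If $0<\lambda_j<k$ for all $j$, then $L=(k,\lambda)$ is big, and $M(L)=\Proj\bigoplus_r H^0(M,rL)$ is the moduli space of semistable parabolic bundles with weight differences $\lambda_j/k$. The stability inequalities are affine in $\lambda/k$, and at the vertices of the cube they express the stability of the $E^I$. Hence $M^\circ$ is open in $M(L)$, again with complement of codimension at least $4$.

In particular, $M(-K_M)$ is a Fano variety with rational Gorenstein singularities, isomorphic to $M$ in codimension one. Thus $M$ is of Fano type, and its Cox ring is finitely generated with rational singularities (ref.\ \cite{GOST15}).

\subsection{Fano varieties attached to nodal curves}\label{construction}

We treat two cases together.
\begin{enumerate}
\item[(a)] $D$ is a thick curve, and $\mathsf{E}$ is its set of nodes. Fix a smooth point $p$ and put $\xi=\mc{O}_D(-p)$. Each component $D_v$, marked by its nodes, gives a variety $M_v$ as above. Let $M=\prod M_v$ and $M^\circ=\prod M_v^\circ$. Let $\Lambda\subseteq \Pic(M)$ consist of the classes with the same level on all factors and the same $\lambda$ at the two branches of each node.
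\item[(b)] $D$ is smooth of genus at least $5$, with a set $\mathsf{E}$ of $m\geq2$ marked points, and $\Lambda=\Pic(M)$.
\end{enumerate}
In both cases, elements of $\Lambda$ are written $(k,\lambda)$ with $\lambda\in\mb{Z}^{\mathsf{E}}$. Grading by the level, we set
$$R=\bigoplus_{L\in\Lambda}H^0(M,L),\qquad X=\Proj R.$$
In case (a) we write $X_D=X$, and for a smooth unmarked curve we put $X_D=N_D$. Let $\Lambda_0\subset\Lambda$ be the subgroup of level zero, and $T$ the torus with character group $\Lambda_0$. For $x\in[0,4]^{\mathsf{E}}$, let $L_x$ be the real class $(4,x)$.

\begin{prop}\label{structure}
The variety $X$ is $\mb{Q}$-Fano. It contains the $T$-torsor $U=\Spec_{M^\circ}\bigoplus_{L\in\Lambda_0}L$ as an open subset. The complement of $U$ has codimension at least $3$ in case \textup{(a)} and at least $2$ in case \textup{(b)}.
\end{prop}

\begin{proof}
The ring $R$ is the ring of invariants of a diagonalizable group acting on the Cox ring of $M$. So it is finitely generated, normal, and has rational singularities by \cite{Bou87}.

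Let $L\in\Lambda$ be big. Cover $M^\circ$ by affine open subsets $\{\sigma\neq0\}$ of $M(L)$, with $\sigma\in H^0(rL)$. Localizing $R$ at these $\sigma$ shows that $U$ is open in $X$, and that it is the preimage of $M^\circ$ under the GIT quotient map $X^{ss}(L)\to M(L)$ for the action of $T$.

Let $z\in X$. Choose a rational point $x$ in the relative interior of the weight polytope of $\ove{Tz}$, which is a subset of $[0,4]^{\mathsf{E}}$. Then $Tz$ is closed in $X^{ss}(L_x)$, so it is determined by its image in the quotient $\Proj\bigoplus_r H^0(M,rL_x)$. Only finitely many semistable loci occur.

Suppose that exactly $f$ coordinates of $x$ lie in $\{0,4\}$. Then $\dim Tz\leq\dim T-f$. Moreover, $L_x$ is trivial on the fibers of a $(\mb{P}^1)^{2f}$-fibration in case (a), and of a $(\mb{P}^1)^{f}$-fibration in case (b). So these points $z$ form a set of codimension at least $3f$, respectively $2f$. If $f=0$ and $z\notin U$, the image of $z$ is not in $M^\circ$, and the codimension is at least $4$.

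Finally, $K_U$ is the pull-back of $K_M\in\Lambda$. Hence $K_X=\mc{O}_X(-4)$, and $\Spec R$ has trivial canonical class. Having rational singularities, $\Spec R$ is Gorenstein and canonical, so $X$ is klt.
\end{proof}

Let $\mu$ be the probability measure on $(0,4)^{\mathsf{E}}$ proportional to $\vol(L_x)\,dx$.

\begin{lemma}\label{beta}
The barycenter of $\mu$ is $(2,\dots,2)$. If $v$ is a $T$-invariant valuation on $X$ with restriction $w$ to $\mb{C}(M)$, then
$$\beta_X(v)=A_M(w)-\int S(L_x;w)\,d\mu(x).$$
\end{lemma}

\begin{proof}
In case (a), every node lies on a cycle of the dual graph. Replacing $\lambda_e$ by $k-\lambda_e$ along a cycle changes an even number of weights on each component, so it preserves $h^0$. In case (b), we use any two marked points instead. Hence the average of the classes in $\Lambda$ of level $4r$, weighted by $h^0$, is exactly $-rK_M$. This gives the first claim.

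Take a basis of $T$-eigenvectors of $H^0(X,-rK_X)$ compatible with $v$. It consists of bases of the spaces $H^0(M,L)$ of level $4r$ compatible with $w$. It defines a basis type divisor $B_X$ on $X$ and a divisor $B\sim_{\mb{Q}}-K_M$ on $M$. By Proposition \ref{structure}, the pair $(X,B_X)$ is crepant birational to the product of $(M,B)$ with a toric variety and its full boundary. Since $v$ is monomial over $w$ in the torus coordinates,
$$A_X(v)-v(B_X)=A_M(w)-w(B).$$
As $r\to\infty$, we have $v(B_X)\to S(-K_X;v)$. The numbers $w(B)$ converge to the stated integral as Riemann sums, by the usual volume asymptotics and dominated convergence.
\end{proof}

\section{Stability thresholds on moduli of parabolic bundles}

In this section, $D$ is a smooth curve of genus $\gamma\geq5$ with $m\geq1$ marked points, $M$ is as in Section \ref{parabolic}, and $G=\Pic^0(D)[2]$ acts by tensor product. After an elementary transformation we assume that $\deg\xi$ is odd, so that $q\colon M\to N$ forgets the lines. We will bound $S(L;w)$ for all big $L$ simultaneously.

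\subsection{Prym loci in invariant subvarieties}

We recall the description of the fixed loci from \cite{NR75b}; see also \cite[Section 2.3]{CR26}. Let $0\neq a\in G$, and let $\pi\colon D_a\to D$ be the associated \'etale double cover, with involution $\sigma$. The fixed locus $N^a$ consists of the bundles $\pi_*F$ with $\Nm F=\xi\otimes a$. These $F$ form two connected components, each isomorphic to $N^a$. The components are exchanged by any $b\in G$ whose Weil pairing with $a$ is non-trivial.

The element $a$ acts on $\mb{P}((\pi_*F)_{x_j})$ as an involution, whose fixed points are the two fibers of $F$ over $x_j$. So $M^a$ is the union, over all choices of lifts $\tilde x_j\in D_a$, of the loci
$$P=\{(\pi_*F;\,F_{\tilde x_1},\dots,F_{\tilde x_m}):\Nm F=\xi\otimes a\}=P^+\sqcup P^-.$$
We call these the \emph{Prym loci}. Their two components $P^{\pm}$ are smooth and are exchanged by $G$.

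\begin{lemma}\label{contain}
Every $G$-invariant rationally connected closed subvariety $Z\subseteq M$ contains a Prym locus.
\end{lemma}

\begin{proof}
Let $\zeta\in K^G(M)$ be the derived push-forward of the structure sheaf of an equivariant resolution of $Z$. Every element of $G$ has trace $1$ on its Euler characteristic. For $a\neq0$, the trace of $a$ on the fiber $\zeta_y$ is locally constant in $y\in M^a$ and vanishes outside $Z$.

Suppose that $Z$ contains no Prym locus. Being invariant, it contains no component of any $M^a$, so all these traces vanish. By the Lefschetz formula on $(\mb{P}^1)^m$, the trace of $a$ on $(q_*\zeta)_x$ is then zero for all $a\neq 0$ and $x\in N^a$.

We now repeat the proof of \cite[Proposition 2.2]{CR26}. Put $h=\gamma-1$, and choose $b,b'\in G$ with non-trivial Weil pairing. Then $N^b$ is an abelian variety of dimension $h$ with a principal polarization $\theta$. The group $G'=\langle b,b'\rangle^{\perp}\oplus\langle b'\rangle$, of order $2\cdot4^h$, acts on it faithfully through the $2$-torsion translations and $-1$. The Lefschetz denominator of $b$ is $4^he^{-4\theta}$ (ref.\ \cite[Proposition 2.9]{CR26}).

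The class $4\theta$ is represented by a $G'$-linearized line bundle $\mc{M}$, the pull-back of a symmetric theta bundle under multiplication by $2$. Let $\zeta'$ be the difference of the two $b$-eigenparts of $q_*\zeta|_{N^b}$. The Lefschetz formula for $b$ gives
$$\chi(N^b,\zeta'\otimes\mc{M})=4^h.$$
A non-trivial $c\in G'$ has finitely many fixed points on $N^b$. At each of them, its trace on $\zeta'$ is the trace of $b+c\neq 0$ on $q_*\zeta$, which is zero. So the virtual $G'$-representation $\chi(N^b,\zeta'\otimes\mc{M})$ is a multiple of the regular one. This is impossible, as $|G'|$ does not divide $4^h$.
\end{proof}

\subsection{Orders of vanishing along a Prym locus}

Fix a Prym locus $P$, and write $\mc{N}_z$ for its normal space at $z$. The cotangent space $T^*_zM$ is the space of traceless strongly parabolic Higgs fields. The subspace $\mc{N}_z^*$ is the $(-1)$-eigenspace of $a$, so it consists of the fields with
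\begin{equation}\label{offdiag}
\pi^*\Phi=\begin{pmatrix}0&\phi\\ \sigma^*\phi&0\end{pmatrix}
\end{equation}
on $F\oplus\sigma^*F$. Here $\phi$ runs through the sections of a line bundle on $D_a$.

\begin{lemma}\label{operators}
Fix finitely many points $z\in P$. There is a line bundle $\mc{A}$ on $M$ with the following property. For each of these points, every line bundle $L$ and every $e\geq0$, each element of $\Sym^e\mc{N}_z\otimes\mc{A}_z$ is the normal part of the symbol at $z$ of a global differential operator $L\to L\otimes\mc{A}$ of order at most $e$.
\end{lemma}

\begin{proof}
Let $\mc{H}$ be the moduli space of stable traceless strongly parabolic Higgs bundles of determinant $\xi$, for small weights. It is smooth, and the Hitchin map $\Phi\mapsto\det\Phi$ is a projective morphism to an affine space (ref.\ \cite{Yok93,Yok95}). It contains $T^*M$ as the locus where the underlying bundle is stable.

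The quasi-parabolic bundles whose Harder--Narasimhan degrees differ by $d\geq1$ have codimension $d+\gamma-1$ in their stack. Their traceless endomorphisms form a space of dimension at most $d+1$, so their Higgs fields form a space of dimension at most $\dim M+d+1$. Hence $\mc{H}\setminus T^*M$ has codimension at least $\gamma-2\geq3$.

Since $D_a$ is connected, \eqref{offdiag} shows that $\det\Phi\neq0$ for $0\neq\Phi\in\mc{N}_z^*$. Thus the Hitchin map is finite on $\mc{N}_z^*$, and $\mc{N}_z^*$ is closed in $\mc{H}$. By Serre vanishing, a sufficiently ample line bundle on $\mc{H}$ has $H^1=0$, and its sections surject onto those of its restriction to each $\mc{N}_z^*$.

On $T^*M$, this bundle is the pull-back of a line bundle $\mc{A}$ on $M$. Using the codimension bound and decomposing by degree, we obtain for all $e\geq 0$
$$H^1(M,\Sym^eT_M\otimes\mc{A})=0,\qquad H^0(M,\Sym^eT_M\otimes\mc{A})\twoheadrightarrow\Sym^e\mc{N}_z\otimes\mc{A}_z.$$
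The sheaf of differential operators $L\to L\otimes\mc{A}$ is filtered by order, with graded pieces $\Sym^eT_M\otimes\mc{A}$. So every global symbol lifts to an operator.
\end{proof}

Next we describe the bisecant curves. Let $z\in P$ correspond to $F$, and let $s\in D_a$ be general. The bundle $\pi_*(F(-s))$ is stable. The bundles containing it with quotient of length one at $\pi(s)$ form a Hecke curve in $M$, on which a line bundle of level $k$ has degree $k$. This curve meets $P$ at $z$ and at the point corresponding to $F(\sigma s-s)$.

Its tangent vector at $z$, as a functional on $\mc{N}_z^*$, evaluates one off-diagonal entry of \eqref{offdiag} at $s$. As $s$ varies, these directions fill a dense subset of an irreducible curve $\Sigma_z$ which spans $\mb{P}(\mc{N}_z)$.

\begin{prop}\label{local}
Let $L$ be a big line bundle of level $k$ on $M$. There is an $\varepsilon>0$ such that, for all $r\gg0$ and every divisorial valuation $w$ whose center contains a Prym locus,
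$$S_r(L;w)\leq\left(\frac k4-\varepsilon\right)A_M(w).$$
\end{prop}

\begin{proof}
There are finitely many Prym loci, so we fix one, $P$. Choose points $z^{\pm}\in P^{\pm}$ and a bundle $\mc{A}$ as in Lemma \ref{operators}. Put $d=(rk+k(\mc{A}))/2$, where $k(\mc{A})$ is the level of $\mc{A}$. At each $z^\pm$, take coordinates $(t,y)$ such that $P=\{y=0\}$ and every $\partial/\partial y_i$ represents a point of $\Sigma_{z^{\pm}}$. Order the monomials in $t$, and those in $y$, by positive real weights which are linearly independent over $\mb{Q}$.

Let $0\neq s\in H^0(rL)$, and put $o=\min(\ord_{P^+}s,\ord_{P^-}s)$. Give $s$ the sign $+$ if $\ord_{P^+}s=o$, and the sign $-$ otherwise. At the point $z^\pm$ of that sign, let $F_s(t,y)$ be the part of $s$ of degree $o$ in $y$. Let $t^\kappa f_s(y)$ be its lowest term in $t$, and $y^\alpha$ the lowest monomial of $f_s$.

The lexicographic order on $(o,\pm,\kappa,\alpha)$, with $+<-$, defines a filtration of $H^0(rL)$ with one-dimensional graded pieces. Let $\Gamma^\pm$ be the sets of pairs $(\kappa,\alpha)$ which occur with each sign. Then $|\Gamma^+|+|\Gamma^-|=h^0(rL)$.

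\emph{Step 1: lowering $\alpha$.} Suppose that $\partial_y^\eta f_s\neq0$. Apply to $s$ an operator of order $|\eta|$ whose normal symbol at $z^\pm$ is $\partial_y^\eta$. It lowers the orders along $P^+$ and $P^-$ by at most $|\eta|$, and only its normal symbol can lower them by exactly $|\eta|$. The resulting section $s'$ of $rL+\mc{A}$ therefore has order $o-|\eta|$, the same sign, the same $\kappa$, and $f_{s'}=\partial_y^\eta f_s$.

Let $\wh\Gamma^\pm$ be the set of all $(\kappa,\alpha')$ with $0\leq\alpha'\leq\alpha$ for some $(\kappa,\alpha)\in\Gamma^\pm$. We have shown that
\begin{equation}\label{count}
|\wh\Gamma^+|+|\wh\Gamma^-|\leq h^0(rL+\mc{A})=(1+o(1))\,h^0(rL).
\end{equation}

\emph{Step 2: bounding $\alpha$.} Suppose that $\partial_u^ef_s\neq0$ for some $u\in\Sigma_{z^\pm}$; we may take $u$ general. Choose $\eta$ with $|\eta|=o-e$ and $(\partial_y^\eta f_s)(u)\neq0$. The section $s'$ of Step 1 vanishes to order at least $e$ along all of $P$.

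Move the bisecant curve of direction $u$ with the point $t\in P^\pm$, and let $u(t)$ be its normal direction. Then $F_{s'}(t,u(t))$ has lowest term $t^\kappa f_{s'}(u)\neq0$. So for general $t$, the section $s'$ is non-zero on this curve, and vanishes to order at least $e$ at two of its points. Hence $e\leq d$.

Thus $\partial_u^ef_s=0$ for all $u\in\Sigma_{z^\pm}$ and $e>d$. Rescale the $y_i$ according to their weights. In the limit, $f_s$ becomes $y^\alpha$, and $\Sigma_{z^\pm}$ becomes a torus-invariant $1$-cycle. This cycle is a union of coordinate lines, and it contains every coordinate point because $\Sigma_{z^\pm}$ does. The vanishing of $\partial_u^ef$ is a closed condition on $(u,f)$. So for each sign and each index $i$, there is an index $i'\neq i$ such that
$$\alpha_i+\alpha_{i'}\leq d\quad\text{on }\Gamma^\pm,\text{ and hence on }\wh\Gamma^\pm.$$

Each row of $\wh\Gamma^\pm$ in the $i$-th direction is an interval starting at $0$. Summing over the rows gives
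\begin{equation}\label{rows}
\sum_{\Gamma^\pm}\alpha_i\leq\sum_{\wh\Gamma^\pm}\alpha_i\leq\frac d2\,|\wh\Gamma^\pm|-\frac12\sum_{\Gamma^\pm}\alpha_{i'}.
\end{equation}

\emph{Step 3: comparison with $w$.} Choose a basis of $H^0(rL)$ compatible with both our filtration and $w$. Let $s^\pm$ be the product of its elements of sign $\pm$. At $z^\pm$, the lowest monomial attached to $s^\pm$ has exponent $\sum_{\Gamma^\pm}\alpha$.

On a general transversal slice to $P^\pm$, the section $s^\pm$ degenerates to its leading form, then to the coefficient of the lowest monomial in $t$, and then to this monomial in $y$. By semicontinuity, its log canonical threshold at the generic point of $P^\pm$ is at least that of the monomial. Since the center of $w$ contains both $P^+$ and $P^-$, we get
$$w(s^\pm)\leq A_M(w)\max_i\sum_{\Gamma^\pm}\alpha_i.$$

Let $i_\pm$ attain these maxima. By \eqref{count} and \eqref{rows},
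$$rh^0(rL)\,S_r(L;w)\leq A_M(w)\Big(\frac{rk}{4}(1+o(1))\,h^0(rL)-\frac12\sum_{\pm}\sum_{\Gamma^\pm}\alpha_{i'_\pm}\Big).$$

All coordinates on $\Gamma^\pm$ are $O(r)$. For $\alpha$ this is Step 2. For $\kappa$, note that $F_s$ is a section of $\Sym^{|\alpha|}\mc{N}^*\otimes L^r$ on $P^\pm$, so its multiplicity at $z^\pm$ is $O(r)$. On the other hand, $\Gamma^\pm\subset\mb{N}^{\dim M}$, and $h^0(rL)$ grows like $r^{\dim M}$. So for some $c>0$, at least half of the $h^0(rL)$ terms of the last sum are at least $cr$. The proposition follows.
\end{proof}

\subsection{Arbitrary valuations}

\begin{theorem}\label{mixed}
Let $L_1,\dots,L_l$ be big line bundles on $M$, and $c_i\in\mb{Q}_{>0}$, with $\sum c_iL_i=-K_M$. For $r\gg0$, the pair $(M,\sum c_iB_i)$ is log canonical for all $r$-basis type divisors $B_i$ of $L_i$.
\end{theorem}

\begin{proof}
Take $r$ so large that Proposition \ref{local} applies to every $L_i$. Let $M'=M(-K_M)$, and let $B'$ be the transform of $B=\sum c_iB_i$ on $M'$. The pairs $(M,B)$ and $(M',B')$ are crepant, so it suffices to treat the latter. For any valuation $w$, the difference $w(B')-w(B)$ is independent of $B$. Hence the maximum $S'(w)$ of $w(B')$ is attained whenever the bases are compatible with $w$.

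Let $c$ be the least log canonical threshold of the divisors $B'$; it is attained because they form a bounded family. Suppose that $c<1$. We have $A_{M'}(w)\geq cS'(w)$ for all $w$. Call a divisorial $w$ \emph{optimal} if equality holds. Every log canonical place of every $(M',cB')$ is optimal.

Let $Z_1,Z_2$ be minimal among the centers of optimal valuations. Choose bases compatible with both corresponding valuations. Then $Z_1$ and $Z_2$ are minimal log canonical centers of one log canonical pair $(M',cB')$, and $-(K_{M'}+cB')$ is ample. Such a pair has a unique minimal center (ref.\ \cite[Theorem 6.6]{Amb03}). This center is of Fano type by subadjunction \cite{FG12}, hence rationally connected \cite{Zh06}. So there is a unique minimal center $Z$ of optimal valuations. It is $G$-invariant and rationally connected.

By the Lefschetz formula on an equivariant resolution, $Z$ contains a fixed point of a given $a\neq0$. This point is a stable parabolic bundle. Otherwise it would be a sum of two line bundles, and the one containing $\ell_1$ would be fixed by tensoring with $a$. For the same reason, its underlying bundle, of odd degree, has no Harder--Narasimhan subbundle and is stable.

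Thus $Z$ meets the open set on which $M'\dashrightarrow M$ is an isomorphism. By Lemma \ref{contain}, its transform in $M$ contains a Prym locus. If $w$ is optimal with center $Z$, then Proposition \ref{local} gives $S'(w)<A_{M'}(w)$, because the level of $\sum c_iL_i$ is $4$. This contradicts $c<1$.
\end{proof}

\begin{corollary}\label{strict}
Let $m\geq2$, and let $\nu$ be a probability measure on $(0,4)^m$ with full support and barycenter $(2,\dots,2)$. Then every divisorial valuation $w$ on $M$ satisfies
$$\int S(L_x;w)\,d\nu(x)<A_M(w).$$
\end{corollary}

\begin{proof}
We first take $\nu=\mu$, and use the variety $X$ of Section \ref{construction}, case (b). The lifts of the elements of $G$ to $X$ form an extension of $G$ by $T$, which is reductive.

Consider a special test configuration which is equivariant for this group. Let $v$ be its valuation, and $w$ the restriction of $v$ to $\mb{C}(M)$. If $w$ is trivial, the test configuration is a product, and $\beta_X(v)=0$. Otherwise, the center of $w$ on $M$ is $G$-invariant. It is dominated by the central fiber, which is a $\mb{Q}$-Fano variety, so it is rationally connected. Lemma \ref{contain}, Proposition \ref{local} and Lemma \ref{beta} then give $\beta_X(v)>0$. By Theorem \ref{Kfacts}(i), $X$ is K-polystable.

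A torus in $\Aut(X)$ containing $T$ acts on the GIT quotient $M$, and it does so trivially by \eqref{TM}. So $T$ is a maximal torus.

Now let $w$ be any divisorial valuation on $M$, and $v$ a $T$-invariant divisorial extension to $X$. Suppose that $\beta_X(v)=0$. By Theorem \ref{Kfacts}(ii), $T\times\mb{G}_m$ acts on a central fiber isomorphic to $X$. This action has finite kernel, because $w$ is non-constant on the non-zero sections of some $L\in\Lambda$. That contradicts the maximality of $T$. Hence $\beta_X(v)>0$, which is the claim for $\mu$.

For general $\nu$, Theorem \ref{mixed} shows that the least concave homogeneous majorant of $S(\,\cdot\,;w)$ on the big cone is at most $A_M(w)$ at $-K_M$. A supporting hyperplane gives a linear function $\ell\geq S(\,\cdot\,;w)$ with $\ell(-K_M)\leq A_M(w)$. Integrating against $\nu$ proves the weak inequality.

If equality holds, then $\ell(-K_M)=A_M(w)$, and $S(L_x;w)=\ell(L_x)$ for all $x$ by continuity. So equality also holds for $\mu$, which we have excluded.
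\end{proof}

\section{Relation to K-moduli spaces}

In this section, $D$ is a thick curve of genus $\gamma$ with $\delta$ nodes, and $M=\prod M_v$.

\subsection{K-polystable limits}

The next lemma is the argument of \cite{Zhu20}, applied to several line bundles at once.

\begin{lemma}\label{product}
Let $M_1$, $L_i$, $c_i$ be as in Theorem \ref{mixed}, and let $L_i'$ be big line bundles on a smooth projective variety $M_2$. Let $w$ be a valuation on $M_1\times M_2$ with restriction $w_2$ to $\mb{C}(M_2)$. Then
$$A_{M_1\times M_2}(w)-\sum c_iS(L_i\boxtimes L_i';w)\geq A_{M_2}(w_2)-\sum c_iS(L_i';w_2).$$
\end{lemma}

\begin{proof}
Suppose first that $w_2=e\cdot\ord_F$, with $F$ a prime divisor on a smooth model $M_2'\to M_2$. Extend $F$ to a full admissible flag. For $r\gg0$ and each $i$, take a basis $t_1,t_2,\dots$ of $H^0(rL_i')$ with strictly increasing flag valuations. Filter $H^0(rL_i)\otimes H^0(rL_i')$ by the subspaces $H^0(rL_i)\otimes\langle t_j,t_{j+1},\dots\rangle$. Choose a basis compatible with this filtration and with $w$.

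Let $B$ be the sum of the resulting basis type divisors, with coefficients $c_i$. Its pull-back to $M_1\times M_2'$ is
$$b\,(M_1\times F)+B',\qquad b=\sum c_iS_r(L_i';\ord_F),$$
where $B'$ does not contain $M_1\times F$.

The restriction of $B'$ to the fiber over the generic point of $F$ specializes, along the rest of the flag, to a divisor on $M_1$ as in Theorem \ref{mixed}. So this restriction is log canonical. By inversion of adjunction, $(M_1\times M_2',\,M_1\times F+B')$ is log canonical over the generic point of $F$. The center of $w$ dominates $F$, so
$$e+w(B')\leq A_{M_1\times M_2'}(w)=A_{M_1\times M_2}(w)-A_{M_2}(w_2)+e.$$
Hence $w(B)-eb\leq A_{M_1\times M_2}(w)-A_{M_2}(w_2)$, and we let $r\to\infty$.

If $w_2$ is trivial, we use any flag on $M_2$. Then $B$ is log canonical over the generic point of $M_2$, which gives the claim.
\end{proof}

\begin{theorem}\label{polystable}
The variety $X_D$ is K-polystable. For every one-parameter smoothing $D_t$ of $D$, the limit of $[N_{D_t}]$ in the K-moduli space is $[X_D]$.
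\end{theorem}

\begin{proof}
By Theorem \ref{Kfacts}(i) for $T$ and Lemma \ref{beta}, it suffices to show that $A_M(w)>\int S(L_x;w)\,d\mu$ for every divisorial $w$ on $M$.

For a set $J$ of components of $D$, let $w_J$ be the restriction of $w$ to $M_J=\prod_{v\in J}M_v$. Let $L_{x,J}$ be the corresponding factor of $L_x$, and put
$$\beta_J=A_{M_J}(w_J)-\int S(L_{x,J};w_J)\,d\mu.$$
Approximate $\mu$ by finitely supported rational measures with the same barycenter. Lemma \ref{product} then shows that $\beta_J$ does not increase when an element is removed from $J$. So it suffices to show that $\beta_J>0$ when $J$ is minimal with $w_J$ non-trivial.

Pick $v\in J$ and let $\mb{K}=\mb{C}(M_{J\setminus\{v\}})$. Then $w_J$ is trivial on $\mb{K}$. It extends to a divisorial valuation $w'$ on $(M_v)_{\ove{\mb{K}}}$ with the same log discrepancy.

Let $V$ be a finite-dimensional complex vector space, and $V'\subset\mb{K}$ a finite-dimensional subspace. An $\ove{\mb{K}}$-subspace of $V\otimes\ove{\mb{K}}$ of dimension $\rho$ meets $V\otimes V'$ in complex dimension at most $\rho\dim V'$. Indeed, a general projection $V\to\mb{C}^\rho$ is injective on it. Applying this to the filtrations of spaces of sections gives $S(L_{x,J};w_J)\leq S(L_{x,v};w')$.

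Since $D_v$ is smooth, its marked points belong to distinct nodes. So the marginal of $\mu$ on the weights of $D_v$ has full support. As $\ove{\mb{K}}$ is abstractly isomorphic to $\mb{C}$, Corollary \ref{strict} applies to $w'$ and gives $\beta_J>0$. Thus $X_D$ is K-polystable.

For the last claim, extend the point $p$ to a section of the smoothing, after a base change. Consider the sum over all $k$ of the dual spaces of $\mathfrak{sl}_2$ conformal blocks of level $k$, with weight $k$ at $p$. We use the following results of Manon \cite{Man18}; see also \cite{BG19,MY20}. This sum is a flat sheaf of graded algebras with locally free graded pieces. Over a smooth curve, its product is that of sections on the moduli stack, so its $\Proj$ is $N_{D_t}$, by an elementary transformation at $p$. Over a nodal curve, the weights at the nodes define an algebra filtration. The associated graded algebra is the sum of the tensor products of the conformal blocks of the components, with matching levels and weights. For $D$, this is our ring $R$.

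Let $X'$ be the $\Proj$ of the algebra over $D$. Lifting generators of $R$, we obtain flat projective degenerations of $N_{D_t}$ to $X'$, and of $X'$ to $X_D$. The cone $\Spec R$ is Gorenstein and canonical, and the effective grading action of $\mb{G}_m$ on it is free in codimension one. These properties pass to nearby fibers. Hence both degenerations are $\mb{Q}$-Gorenstein families of $\mb{Q}$-Fano varieties. By openness, $X'$ is K-semistable, and its image in the K-moduli space is $[X_D]$.
\end{proof}

\subsection{Computation of deformation spaces}

For a node $e$, let $\chi_e\in\Lambda_0$ be the class with $\lambda_e=2$ and all other weights zero. We view it as a character of $T$.

\begin{lemma}\label{H1}
The $T$-module $H^1(U,T_U)$ is isomorphic to a submodule of
$$\mb{V}=\mb{C}^{3\gamma-3-\delta}\oplus\bigoplus_{e}\big(\mb{C}_{\chi_e}\oplus\mb{C}_{-\chi_e}\big).$$
\end{lemma}

\begin{proof}
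Removing a subset of codimension at least $4$ from a smooth variety does not change the cohomology of a vector bundle in degrees at most $2$. So we may pass freely between $M_v$, $M_v^\circ$ and the $M_v^I$. Let $\mathfrak{t}$ be the Lie algebra of $T$. For $L\in\Lambda_0$, the tangent sequence of $U\to M^\circ$ gives an exact sequence
$$\mathfrak{t}\otimes H^1(M,L)\to H^1(U,T_U)_L\to H^1(M,T_M\otimes L)\xrightarrow{\ \partial\ }\mathfrak{t}\otimes H^2(M,L).$$
For $L=\mc{O}_M$, the bound \eqref{TM} shows that the weight space has dimension at most $\sum_v(3\gamma_v-3+m_v)=3\gamma-3-\delta$.

Consider a non-trivial class $L_v=(0,\lambda)$ on one factor. It has no sections. After an elementary transformation, we may assume that all $\lambda_j\leq0$. Push forward along the $(\mb{P}^1)^{m_v}$-fibration which forgets the lines. We find that $H^1(L_v)=0$, unless exactly one $\lambda_j$ is non-zero and $\lambda_j=-2-i$ with $i\geq0$.

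In that case, $H^1(L_v)$ is the space of sections of the normalized $i$-th symmetric power of the universal bundle at $x_j$, which is self-dual. This is the space of sections of the level zero class with $\lambda_j=i$. So it vanishes for $i>0$, and is one-dimensional for $i=0$.

When $i=0$, the bundle $L_v$ is the relative canonical bundle of the $\mb{P}^1$-fibration forgetting $\ell_j$. Restricting to its fibers shows that every section of $T_{M_v}\otimes L_v$ is vertical, so $h^0(T_{M_v}\otimes L_v)=1$.

Now let $L\in\Lambda_0$ be non-trivial. Every node joins two distinct components, so at least two factors $L_v$ are non-trivial. By the K\"unneth formula, $H^1(M,L)=0$. Moreover, $H^1(M,T_M\otimes L)$ is a sum of terms
$$H^0(T_{M_v}\otimes L_v)\otimes H^1(L_{v'}),$$
where all other factors of $L$ are trivial. It therefore vanishes unless $L=\pm\chi_e$, and then it has dimension two.

It remains to see that $\partial\neq0$ in this case. After elementary transformations at both branches of $e$, we may assume that $L=-\chi_e$. Let $Q\simeq\mb{P}^1\times\mb{P}^1$ be a general fiber of the map forgetting the two lines at $e$, so that $L|_Q=K_Q$. Our two classes are vertical, and they restrict to a basis of $H^1(Q,T_Q\otimes K_Q)\simeq H^1(Q,\Omega_Q)$. The component of $\partial$ along the character $L$ is contraction with $c_1(L)$. On $Q$ it becomes the cup product with $c_1(K_Q)$, which is non-zero.
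\end{proof}

\begin{theorem}\label{unobstructed}
The K-moduli stack is smooth at $[X_D]$. Its tangent space there is $H^1(U,T_U)\simeq\mb{V}$, of dimension $3\gamma-3+\delta$.
\end{theorem}

\begin{proof}
Let $[\Spec\mathsf{A}/\Aut(X_D)]$ be a local chart, and $\wh{\mathsf{A}}$ the completion of $\mathsf{A}$ at the fixed point. As $X_D$ is normal, a first order deformation is determined by its restriction to $U$. By Lemma \ref{H1}, we can write $\wh{\mathsf{A}}=\mb{C}[[\mb{V}]]/\mc{I}$ for a $T$-invariant ideal $\mc{I}$.

By Theorems \ref{Nfacts} and \ref{polystable}, the point $[X_D]$ lies in the closure of a $(3\gamma-3)$-dimensional family of distinct K-stable varieties. So the quotient of $\Spec\mathsf{A}$ by $\Aut(X_D)$ has dimension at least $3\gamma-3$ at this point, and therefore so does its quotient by $T$.

The characters $\chi_e$ are linearly independent. Hence $\mb{C}[[\mb{V}]]^T$ is a power series ring in exactly $3\gamma-3$ variables, and $\mc{I}$ contains no non-zero invariant. Every eigenvector in $\mc{I}$ becomes invariant after multiplication by a suitable monomial. So $\mc{I}=0$.
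\end{proof}

\section{The Deligne--Mumford compactification as a K-moduli space}

In this section, we prove Theorem \ref{intro-main}. Fix $g,n$ with $2g-2+n>0$.

\subsection{Characteristic covers}

We regard a smooth $n$-pointed curve $C$ of genus $g$ as a hyperbolic orbifold, with a point of order $i+3$ at the $i$-th marking. Its fundamental group $\Pi$ has a torsion-free characteristic subgroup $\Pi_0$ of finite index; for $n=0$ we take $\Pi_0=\Pi$. Put
$$\Pi_1=[\Pi_0,\Pi_0]\,\Pi_0^{2},\qquad \Pi_2=[\Pi_1,\Pi_1]\,\Pi_1^{12},\qquad H=\Pi/\Pi_2.$$
Iterated homology covers of this kind were used by Looijenga \cite{Loo94}. Since $\Pi_2$ is characteristic, it defines an $H$-cover $D\to C$ which depends only on the pointed curve $C$. Its genus $\gamma$ is at least $5$.

When $C$ degenerates to a stable pointed curve $C_0$, the curve $D$ degenerates to a stable curve $D_0$, which is an admissible $H$-cover of $C_0$ (ref.\ \cite{ACV03}). Each of $C_0$ and $D_0$ determines the other up to finitely many choices.

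\begin{lemma}\label{thick}
If $C_0$ is singular, then $D_0$ is thick.
\end{lemma}

\begin{proof}
Let $S_i$ be the closed surface with fundamental group $\Pi_i$. On $S_i$, consider the system of loops lying over the vanishing cycles of $C_0$. Its complementary pieces have negative Euler characteristic, and $D_0$ is obtained from $S_2$ by pinching the loops.

A lift of a non-separating loop is non-separating, as one sees in rational homology. A separating loop on $S_0$ lifts to two non-separating loops on any double cover which is connected over both sides. Since $S_1$ dominates all double covers of $S_0$, every loop of the system on $S_1$, and hence on $S_2$, is non-separating.

Take a loop on $S_1$. On the double cover dual to it, the two sides of each lift lie in different pieces. This cover is dominated by $S_2$, so the components of $D_0$ are smooth.

Finally, each loop on $S_1$ has order $12$ in $H_1(S_1,\mb{Z}/12)$. Consider a piece of $S_1$ of genus $g'$ with $m\geq1$ boundary circles. A piece of $S_2$ above it has degree $d\geq12$, and its genus $\gamma'$ satisfies
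$$2\gamma'-2=d\left(2g'-2+\tfrac{11}{12}m\right)\geq 12\cdot\tfrac34.$$
Thus $\gamma'\geq5$.
\end{proof}

Let $\xi$ be the determinant defining $N_D$. Let $\wh H$ be the group of transformations $E\mapsto h^*E\otimes\eta$ of $N_D$, where $h\in H$ and $\eta^2\simeq\xi\otimes h^*\xi^{-1}$. It is an extension of $H$ by $\Pic^0(D)[2]$. The quotient $Y_C=N_D/\wh H$ does not depend on $\xi$.

\begin{prop}\label{interior}
The group $\wh H$ acts freely on $N_D$ outside a subset of codimension at least $3$. The variety $Y_C$ is a K-polystable $\mb{Q}$-Fano variety, and it determines the pointed curve $C$.
\end{prop}

\begin{proof}
It suffices to consider elements $\hat h$ of prime order $l$. If $\hat h\in\Pic^0(D)[2]$, its fixed locus has dimension $\gamma-1$.

Otherwise, suppose that its image $h\in H$ has $f$ fixed points and that $D/h$ has genus $\gamma'$. At a fixed point $E$, the element $\hat h$ acts on $\ad E$, with eigenvalues of the form $1,\zeta,\zeta^{-1}$ over each fixed point of $h$. Riemann--Roch on $D/h$ gives
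$$\dim H^1(D,\ad E)^{\hat h}\leq3\gamma'-3+f.$$
Since $2\gamma-2=l(2\gamma'-2)+(l-1)f$, this is at most $2\gamma-1$. In both cases, the fixed locus has codimension at least $\gamma-2\geq3$. So $Y_C$ is K-polystable by Theorems \ref{Kfacts}(iii) and \ref{Nfacts}(iii).

As $N_D$ is smooth and simply connected, it is the universal cover of $Y_C$ among covers \'etale in codimension one. Hence $Y_C$ determines $\wh H\subseteq\Aut(N_D)$. By Theorem \ref{Nfacts}(ii), it determines $H\subseteq\Aut(D)$, and so $C=D/H$. The markings are the branch points, distinguished by their orders.
\end{proof}

\begin{lemma}\label{countable}
A given variety is isomorphic to $X_D$ for at most countably many smooth or thick curves $D$ of genus $\gamma$.
\end{lemma}

\begin{proof}
For smooth $D$ this is Theorem \ref{Nfacts}(ii). Let $D$ be thick. The linear algebraic group $\Aut(X_D)$ has countably many conjugacy classes of tori, and each torus has finitely many GIT quotients. The variety $\prod M_v$ is a small $\mb{Q}$-factorial modification of one of these quotients. The morphisms $\mb{P}(\mc{E}_x)\to N_{D_v}$, for the nodes $x\in D_v$, are obtained from it by contractions.

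Such modifications and contractions are determined by divisor classes, so there are countably many possibilities for these morphisms. By Theorem \ref{Nfacts}(i) and (ii), each of them determines $(D_v,x)$ up to finitely many choices. Since $\Aut(D_v)$ is finite, the lemma follows.
\end{proof}

\subsection{Proof of the main theorem}

The construction of $Y_C$ works in families, \'etale locally on the base. It therefore gives a morphism from $M_{g,n}$ to the K-moduli space $M^K$ of $\mb{Q}$-Fano varieties of the appropriate dimension and volume. This morphism is injective by Proposition \ref{interior}. Let $W$ be the closure of its image, and let $\Gamma\subseteq\ove{M}_{g,n}\times W$ be the closure of its graph.

\begin{prop}\label{boundary}
Let $([C_0],[Y_0])\in\Gamma$, with $Y_0$ K-polystable. Then $Y_0\simeq X_{D_0}/\wh H$, for an admissible $H$-cover $D_0$ of $C_0$ as above and some action of $\wh H$ on $X_{D_0}$. The K-moduli stack is smooth at $[Y_0]$. If $C_0$ is smooth, its tangent space has dimension $3g-3+n$.
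\end{prop}

\begin{proof}
Choose a pointed smooth curve mapping to $\Gamma$, with the marked point going to the given point and the general point lying over $M_{g,n}$. After a finite base change, we have families $C_t$ and $D_t$ with limits $C_0$ and $D_0$. We also have a $\mb{Q}$-Gorenstein family $\mc{Y}$ with general fiber $Y_{C_t}$ and special fiber $Y_0$.

Let $\mc{X}$ be the normalization of $\mc{Y}$ in the total space of the family $N_{D_t}$. After a further base change, its special fiber $X_0$ is reduced. Then $\mc{X}\to\mc{Y}$ is an $\wh H$-cover which is \'etale in codimension one.

Since $(\mc{Y},Y_0)$ is plt, so is $(\mc{X},X_0)$. As $X_0$ is connected, it is a $\mb{Q}$-Fano variety, and $X_0\to Y_0=X_0/\wh H$ is crepant by adjunction. By Theorem \ref{Kfacts}(iii), $X_0$ is K-polystable. Lemma \ref{thick}, Theorem \ref{polystable} and the separatedness of the K-moduli space give $X_0\simeq X_{D_0}$. When $C_0$ is smooth, we use Theorem \ref{Nfacts}(iii) instead.

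By Proposition \ref{structure}, $X_0$ is smooth in codimension two. On the locus where $\mc{X}$ is smooth over the base, the fixed locus of any element of $\wh H$ is also smooth over the base. So Proposition \ref{interior} bounds the fixed loci on $X_0$ as well. Hence the set $U'\subseteq X_0$ of smooth points with trivial stabilizer has complement of codimension at least $3$.

The deformation space of $X_0$ is smooth, with tangent space $H^1(U',T_{U'})$. This follows from Theorem \ref{unobstructed} if $D_0$ is thick, and from Theorem \ref{Nfacts}(i) if $D_0$ is smooth. Its $\wh H$-fixed locus $\Delta$ is therefore smooth, with tangent space
$$H^1(U',T_{U'})^{\wh H}=H^1(U'/\wh H,T_{U'/\wh H}).$$

The quotient of the family over $\Delta$ is a $\mb{Q}$-Gorenstein deformation of $Y_0$. Since $Y_0$ is normal, its first order deformations inject into the space above. So the map from the smooth germ $\Delta$ to the $\mb{Q}$-Gorenstein deformation space of $Y_0$ is bijective on tangent spaces. It is therefore an isomorphism of formal germs.

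If $C_0$ is smooth, the tangent space is $H^1(D_0,T_{D_0})^H$, which has dimension $3g-3+n$.
\end{proof}

\begin{theorem}\label{main}
The variety $W$ is a connected component of the scheme $M^K$, and the K-moduli stack is smooth over $W$. The map $C\mapsto Y_C$ extends to an isomorphism $\ove{M}_{g,n}\simeq W$.
\end{theorem}

\begin{proof}
By Proposition \ref{boundary}, the stack is smooth at the closed points over $W$, hence at all points over $W$. So $M^K$ is normal along $W$. Its dimension at the points $[Y_C]$ is at most $3g-3+n=\dim W$. Thus $W$ is an irreducible component of $M^K$. By normality, it meets no other component, and $M^K$ is reduced along it. So $W$ is a normal connected component.

Both projections of $\Gamma$ are proper. They are birational, because $M_{g,n}\to W$ is injective and dominant. We show that they have finite fibers.

Fix $C_0$. There are finitely many choices of $D_0$. For each of them, there are finitely many conjugacy classes of homomorphisms from the finite group $\wh H$ to the linear algebraic group $\Aut(X_{D_0})$. By Proposition \ref{boundary}, the fiber of $\Gamma$ over $[C_0]$ is finite.

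Fix $Y_0$. The fundamental group of its smooth locus is finitely generated. So $Y_0$ has finitely many covers of degree $|\wh H|$ which are \'etale in codimension one. By Proposition \ref{boundary} and Lemma \ref{countable}, there are countably many possibilities for $D_0$, and hence for $C_0$. The fiber of $\Gamma$ over $[Y_0]$ is thus countable, and therefore finite.

Since $\ove{M}_{g,n}$ and $W$ are normal, Zariski's Main Theorem gives $\ove{M}_{g,n}\simeq\Gamma\simeq W$.
\end{proof}

\begin{remark}\label{limits}
We have not determined the K-moduli compactification of the varieties $N_C$ themselves. It is natural to ask whether it is the next Hassett--Keel model $\ove{M}_g(9/11)$. Two steps of our argument need the passage to a cover. At a separating node, the symmetry used in Lemma \ref{beta} is absent. On a rational component, there are no $2$-torsion line bundles to produce Prym loci. Whether the models $\ove{M}_g(\alpha)$ with $\alpha\leq9/11$ are K-moduli spaces in every genus is left open here.
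\end{remark}

\end{document}
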